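\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title[Reciprocity for twisted moments to an arbitrary modulus]{Reciprocity for twisted moments of Dirichlet and modular $L$-functions to an arbitrary modulus, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
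Blomer, Humphries, Khan and Milinovich proved a Motohashi-type identity for the fourth moment of Dirichlet $L$-functions to a prime modulus, twisted by $\chi(a)\overline\chi(b)$ with $a\asymp b$ squarefree. We prove such an identity for all moduli $q$, all twists and any two Hecke eigenforms of level one, with estimates that are uniform in the height $T$, and we identify its polar term with the predicted main term. As an application, we evaluate asymptotically the fourth moment of Dirichlet $L$-functions, and the second moment of the twists of a cusp form, multiplied by the square of an arbitrary Dirichlet polynomial of length $(qT)^{1/4-\eps}$. The error term depends only on the $\ell^2$-norm of the coefficients. The Ramanujan and Selberg conjectures are avoided by means of a bound of sixth moment type for triple product periods.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A reciprocity formula}
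Motohashi \cite{Mo} found that a weighted fourth moment of the Riemann zeta function is, up to explicit terms, a cubic moment of automorphic $L$-functions of level one. Blomer, Humphries, Khan and Milinovich \cite[Theorem 1]{BHKM} obtained a version for characters modulo $q$ weighted by $\chi(a)\overline\chi(b)$, in which the dual forms have level $ab$. They assume that $q$ is prime, that $a,b$ are squarefree and of the same size, and that the archimedean test function is fixed and has prescribed zeros. We remove these assumptions, and we allow both factors of degree two to be cuspidal.

Let $f_1,f_2$ be Hecke eigenforms for $\mathrm{SL}_2(\Z)$ with eigenvalues $\lambda_1,\lambda_2$. Each may be a holomorphic cusp form, a Maa{\ss} cusp form, or an Eisenstein series $f_j=E_{\nu_j}$, where $L(s,E_\nu\times\chi)=L(s+\nu,\chi)L(s-\nu,\chi)$. Put $\sigma=2s-1$. Throughout, the complex numbers $\sigma,\nu_1,\nu_2$ have bounded imaginary parts, and real parts that are sufficiently small in terms of $\eps$.

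For $T\ge1$, a \emph{test function of height $T$} is a function $F$ whose transform $K(x)=\int_\R F(t)x^{-it}\,dt$ satisfies
\begin{equation}\label{K}
(x\partial_x)^jK(x)\ll_{j,C}T^{j+1}(1+T|x-1/x|)^{-C}\qquad(x>0)
\end{equation}
for all $j,C\geq0$. Then $F$ is entire and $F(t)\ll(1+|t|/T)^{-C}$ in horizontal strips. An example is $F_0(t/T)$, for any entire $F_0$ that decays rapidly in horizontal strips. For $(a,b)=(ab,q)=1$ we study the sum over primitive characters
\[
\cT_{a,b,q}=\sums_{\chi\bmod q}\chi(a)\overline\chi(b)\int_\R L(s+it,f_1\times\chi)L(s-it,f_2\times\overline\chi)\Big(\frac ba\Big)^{it}F(t)\,dt.
\]

We first describe the main term. For $\kappa\in\{0,1\}$ let $\gamma_\kappa(z)$ and $\gamma_\kappa(z,f)$ be the gamma factors in the functional equations
\begin{align*}
L(z,\chi)&=\tau(\chi)q^{-z}\gamma_\kappa(z)L(1-z,\overline\chi),\\
L(z,f\times\chi)&=\tau(\chi)^2q^{-2z}\gamma_\kappa(z,f)L(1-z,f\times\overline\chi)
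\end{align*}
for primitive $\chi$ with $\chi(-1)=(-1)^\kappa$. By meromorphic continuation, let
\[
Z_{a,b}(s;f_1,f_2)=\sum_{am=bn,\ (mn,q)=1}\frac{\lambda_1(m)\lambda_2(n)}{(mn)^s},
\]
and put
\begin{equation}\label{recipe}
\begin{split}
\mathcal Z_\kappa(t)={}&Z_{a,b}(s;f_1,f_2)+q^{-2\sigma}\gamma_\kappa(s+it,f_1)\gamma_\kappa(s-it,f_2)Z_{b,a}(1-s;f_1,f_2)\\
&+\sum_{\mu_1=\pm\nu_1}\sum_{\mu_2=\pm\nu_2}(-1)^\kappa q^{\mu_1+\mu_2-\sigma}\gamma_\kappa(s-\mu_1+it)\gamma_\kappa(s-\mu_2-it)\\
&\qquad\qquad\times Z_{a,b}\big(\tfrac{1+\mu_1+\mu_2}2;E_{(\sigma+\mu_1-\mu_2)/2},E_{(\sigma-\mu_1+\mu_2)/2}\big),
\end{split}
\end{equation}
where the double sum is present only if both forms are Eisenstein series. These are the terms predicted by the recipe of \cite{CFKRS}. With $\phi^*(q)$ the number of primitive characters, we define
\[
\cP_{a,b,q}=\frac{\phi^*(q)}2\sum_{\kappa=0,1}\int_\R\mathcal Z_\kappa(t)F(t)\,dt+\delta_{q=1}\mathcal R_{a,b},
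\]
where
\[
\mathcal R_{a,b}=2\pi\Big(\sum_\pm\Res_{z=\sigma\pm\nu_2}-\sum_\pm\Res_{z=1\pm\nu_1}\Big)L(z,f_1)L(2s-z,f_2)\Big(\frac ab\Big)^{s-z}F(i(s-z)).
\]
A cusp form contributes no residues.

On the spectral side, $\int_{(N)}d\pi$ runs over the generic spectrum of conductor $c_\pi\mid N$ and trivial central character. It is a sum over holomorphic and Maa{\ss} newforms plus an integral over Eisenstein series. We write $t_\pi$ for the spectral parameter (the weight, if $\pi$ is holomorphic) and $\theta_\pi=|\Im t_\pi|$. Put
\begin{equation}\label{defM}
\begin{split}
\cM_{a,b,q}&=q^{1/2-\sigma}\int_{(ab)}\Lambda_\pi(q)L(\tfrac12+\sigma,\pi)\Theta_{a,b}(\pi)\,d\pi,\\
\Lambda_\pi(q)&=\sum_{l\mid q}\mu(l)\lambda_\pi(q/l)l^{-1/2-\sigma}.
\end{split}
\end{equation}
The weight $\Theta_{a,b}(\pi)$, defined in \eqref{defTheta}, is built from triple product periods of $f_1,f_2,\pi$ and does not depend on $q$. Let $\theta=7/64$. The function $\rho(n)\le n^\theta$ below, defined in Section \ref{conv}, equals $1$ unless some $f_j$ is a Maa{\ss} cusp form.

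\begin{theorem}\label{thm1}
Let $q,a,b$ be any positive integers with $(a,b)=(ab,q)=1$, and let $F$ be a test function of height $T$. Then
\begin{align}
\cT_{a,b,q}&=\cP_{a,b,q}+\sum_{d,r_1,r_2}c_q(d,r_1,r_2)\,\cM_{ar_1,br_2,d},\label{rec1}\\
\cM_{a,b,q}&=\sum_{d,r_1,r_2}c'_q(d,r_1,r_2)\big(\cT_{ar_1,br_2,d}-\cP_{ar_1,br_2,d}\big).\label{rec2}
\end{align}
The sums run over $d\mid q$ and $r_1r_2\mid(q/d)^2$ with $(r_1,r_2)=(r_1r_2,d)=1$. The coefficients are given in Section \ref{prim} and do not depend on $a,b,F$. For every $C$ we have
\begin{gather}
c_q(d,r_1,r_2),\ c'_q(d,r_1,r_2)\ll q^\eps(q/d)^{2\theta}(r_1r_2)^{-1/2},\label{cbound}\\
\cP_{a,b,q}\ll(abqT)^\eps\Big(\frac{qT\rho(ab)}{(ab)^{1/2}}+\delta_{q=1}\Big(\frac ab+\frac ba\Big)^{1/2}\Big),\label{Pbound}\\
\int_{(ab)}|\Theta_{a,b}(\pi)|^2\,T^{-2\theta_\pi}(1+|t_\pi|)^C\,d\pi\ll T(abT)^\eps.\label{Theta2}
\end{gather}
If $f_1=E_{\nu_1}$ and $\pi$ is cuspidal, then moreover
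\begin{equation}\label{Theta1}
\Theta_{a,b}(\pi)=L(\tfrac12+\nu_1,f_2\times\pi)\cdot O\Big(\frac{(abT)^\eps\,T^{1/2+\theta_\pi}\rho(ab/c_\pi)}{(ab)^{1/2}(1+|t_\pi|)^C}\Big).
\end{equation}
\end{theorem}

The setting of \cite[Theorem 1]{BHKM} has $f_1$ Eisenstein, $q$ prime and $T=1$. There \eqref{Theta1} exhibits the cubic moment, and the terms $d=1$ in \eqref{rec2} play the part of the correction attached to the trivial character. For every $q$, the identity \eqref{rec2} involves only the spectrum of level $ab$.

We use the period method proposed by Michel and Venkatesh \cite[Section 4.5]{MV}, with vectors chosen in the Kirillov model as in Blomer and Harcos \cite{BH1}. For two Eisenstein series, Nelson \cite{Ne} and Wu \cite{Wu} have proved very general identities of Motohashi type whose weights are local integrals; see also Kwan \cite{Kw}. So the existence of an identity is not the new point. What Theorem \ref{thm1} adds is the evaluation of the polar term and the control of the weights, uniformly in $a,b,q,T$.

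\subsection{A sixth moment}
To use \eqref{rec1} we must deal with the factors $\Lambda_\pi(q)$ and $T^{\theta_\pi}$, which are not known to be small. As in \cite{BM,BHKM}, we isolate them by the Cauchy--Schwarz inequality. The following theorem bounds what remains.

\begin{theorem}\label{thm2}
For $Q\geq1$ and every $C$,
\[
\sum_{\substack{ab\le Q\\(a,b)=1}}\int_{(ab)}\big|L(\tfrac12+\sigma,\pi)\Theta_{a,b}(\pi)\big|^2\,T^{-2\theta_\pi}(1+|t_\pi|)^C\,d\pi\ll(QT)^{1+\eps}.
\]
\end{theorem}

By \eqref{Theta2}, this is what the Lindel\"of hypothesis would give. For two Eisenstein series it is a shifted and weighted form of the sixth moment in \cite[Theorem 2]{BHKM}. Our proof is different and covers cusp forms as well.

\subsection{Moments twisted by Dirichlet polynomials}
For arbitrary complex coefficients let
\[
A(t,\chi)=\sum_{m\le M}\alpha_m\chi(m)m^{-it},\qquad B(t,\chi)=\sum_{m\le M}\beta_m\chi(m)m^{-it}.
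\]

\begin{theorem}\label{thm3}
Let $q,T,M\ge1$, and let $F$ be a test function of height $T$. Then
\begin{multline*}
\sums_{\chi\bmod q}\int_\R L(s+it,f_1\times\chi)L(s-it,f_2\times\overline\chi)A(t,\chi)\overline{B(t,\chi)}F(t)\,dt\\
=\sum_{\substack{(a,b)=1\\(abh,q)=1}}\alpha_{ah}\overline{\beta_{bh}}\,\cP_{a,b,q}+O\Big((qTM)^\eps\big((qT)^{3/4}M+(qT)^{1/2}M^2\big)\|\alpha\|_2\|\beta\|_2\Big).
\end{multline*}
\end{theorem}

The natural size of the main term is $qT\|\alpha\|_2\|\beta\|_2$. We therefore save a power whenever $M\le(qT)^{1/4-\eta}$ with $\eta>0$, whatever the relative size of $q$ and $T$. If $T\ge(qM)^\eps$, one may also take $F(t)=F_0(t/T)$ for any Schwartz function $F_0$, since cutting $K$ off smoothly to $[\frac12,2]$ changes $F$ by $O(T^{-C}(1+|t|)^{-C})$.

\begin{theorem}\label{thm4}
Let $f$ be a Hecke cusp form for $\mathrm{SL}_2(\Z)$, or let $f=E_0$, so that $L(s,f\times\chi)=L(s,\chi)^2$. For all $q,T,M\geq1$,
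\begin{align*}
\sum_{\chi\bmod q}\int_{-T}^T|L(\tfrac12+it,f\times\chi)A(t,\chi)|^2\,dt&\ll(qTM)^\eps\big(qT+(qT)^{1/2}M^2\big)\|\alpha\|_2^2,\\
\sum_{\chi\bmod q}|L(\tfrac12,f\times\chi)A(0,\chi)|^2&\ll(qM)^\eps\big(q+q^{1/2}M^2\big)\|\alpha\|_2^2.
\end{align*}
\end{theorem}

For $f=E_0$ and $M\le q^{1/4}$, the second bound is proved in \cite[Theorem 4]{BHKM} for prime $q$ and $\alpha$ supported on squarefree numbers, with $M\|\alpha\|_\infty^2$ in place of $\|\alpha\|_2^2$. It is remarked there that a short $t$-average would allow an asymptotic formula. For composite $q$, the bounds of Watt \cite{Wa2} depend on $\theta$ and on the largest prime factor of $q$. Those of Harman, Watt and Wong \cite{HWW} are designed for $q$ small compared with $T$.

For the zeta function, Deshouillers and Iwaniec \cite{DI} reached the length $T^{1/5}$ with the $\ell^2$-norm, and Watt \cite{Wa1} reached $T^{1/4}$ with the $\ell^\infty$-norm. Bettin, Bui, Li and Radziwi\l\l\ \cite{BBLR} proved the corresponding asymptotic formula. For cusp forms and $q=1$, Andersen and Thorner \cite{AT} reached the exponent $\frac14-\frac\theta2=\frac{25}{128}$ in any level. In level one, Theorem \ref{thm3} gives $\frac14$ unconditionally, and extends it to all $q$.

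Two limitations remain. We do not pass the exponent $\frac14$. Theorem \ref{thm4} already contains the Burgess bound $L(\frac12,f\times\chi)\ll q^{3/8+\eps}$, and a larger exponent would improve that bound for every $f$ and $\chi$. Also, Theorem \ref{thm3} needs a $t$-average, though one of bounded length suffices. At the central point alone, the known asymptotic formulae allow much shorter polynomials. Gao, Wu and Zhao \cite{GWZ} reach $q^{1/22-\eps}$ for the fourth moment; see \cite{BFKMMS} for cusp forms.

\subsection{Heuristics}
This subsection is only a guide to the proofs. Take vectors $\varphi_j$ attached to $f_j$, and let $\Phi(z)=\varphi_1(az)\varphi_2(bz)$, a function of level $N=ab$. The moment is essentially the integral of $\sum_{x\bmod q}\Phi(z+x/q)$ along a geodesic. The spectral expansion of $\Phi$ gives Theorem \ref{thm1}, with $|\Theta_{a,b}(\pi)|\lessapprox T^{1/2+\theta_\pi}\|\Phi_\pi\|$.

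For Theorem \ref{thm2} we open $|L(\frac12,\pi)|^2$ as a sum of Hecke eigenvalues $\lambda_\pi(\ell)$ with $\ell\lessapprox Q$. This leads to
\[
\int\varphi_1(N\ell z)\,\varphi_2(\ell z)\,\overline{\varphi_1(Nz)\varphi_2(z)},
\]
which can be expanded in level $N$ or in level $\ell$. This symmetry is known from \cite{MV,AK,BK,Zac}. In level $\ell$, the average over $N\asymp Q$ becomes a smooth sum of $\lambda_\pi(N)N^{-1/2}$ whose length is at least the conductor. Such a sum is $O(Q^\eps)$ by the convexity bound, unless $L(s,\pi)$ has a pole. That happens only in conductor one, and we show directly that this part of $\Phi$ is small.

\section{Preliminaries}

\subsection{Conventions and Hecke theory}\label{conv}
Implied constants may depend on $\eps$ and $C$, on the cuspidal $f_j$, on the bound for the imaginary parts of the parameters, and on the constants in \eqref{K}.

We call the parameters $\sigma,\nu_1,\nu_2,\dots$ \emph{generic} if no non-trivial combination of them with coefficients $0,\pm1$ vanishes. Our parameter region is covered by finitely many small polydiscs whose distinguished boundaries are generic; take radii in the ratio $1:2:4:\cdots$. By the maximum principle, a holomorphic quantity need only be estimated on these boundaries. All estimates for generic parameters are meant there.

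Let $\rho$ be completely multiplicative, with $\rho(p)$ the largest modulus of a Satake parameter at $p$ of a cuspidal $f_j$, and $\rho(p)=1$ if there is none. By \cite{Ki} and Rankin--Selberg theory,
\begin{equation}\label{rho}
\lambda_j(n)\ll n^\eps\rho(n),\qquad1\le\rho(n)\le n^\theta,\qquad\sum_{n\le x}\rho(n)^2/n\ll x^\eps.
\end{equation}
The Hecke relations give, for $\Re z\geq\frac12-\eps$ and in the sense of analytic continuation,
\begin{equation}\label{RS}
\zeta(2z)\sum_n\lambda_j(kn)\lambda_\pi(n)n^{-z}=L(z,f_j\times\pi)\cdot O\big((kc_\pi)^\eps\rho(k)\big),
\end{equation}
the last factor being a finite Euler product.

Let $G=\mathrm{PGL}_2(\R)$ and
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad[y]=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Let $\Gamma_0(N)\subset\mathrm{PGL}_2(\Z)$ be the usual subgroup of index $\iota(N)=N\prod_{p\mid N}(1+1/p)$, and give $X_N=\Gamma_0(N)\backslash G$ its invariant probability measure. We write $(\Psi|d)(g)=\Psi([d]g)$. For $(\ell,N)=1$, let $\sA_\ell\Psi$ be the average of $\Psi|\ell$ over $\Gamma_0(N\ell)\backslash\Gamma_0(N)$. This is a self-adjoint contraction of $L^2(X_N)$. The Hecke operator with eigenvalues $\lambda_\pi(n)$ is
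\begin{equation}\label{hecke}
\sT_n=n^{-1/2}\sum_{\ell j^2=n}\iota(\ell)\sA_\ell.
\end{equation}

\subsection{Kirillov functions}\label{kir}
Let $\mathcal S$ be the space of smooth functions on $\R^\times$ that decay faster than any power at $0$ and $\infty$, together with all derivatives. For a form $f$ as above with eigenvalues $\lambda$, and for $W\in\mathcal S$, there is a smooth Hecke eigenfunction $\varphi$ on $X_1$ with
\begin{equation}\label{four}
\varphi(n(x)[y])=\sum_{m\ne0}\frac{\lambda(|m|)}{|m|^{1/2}}W(my)e(mx).
\end{equation}
It depends continuously on $W$, and its derivatives are functions of the same kind. In estimates for such functions, the implied constant includes a continuous seminorm of each $W$, to the appropriate power.

For cuspidal $f$ this is the theory of the Kirillov model \cite{BH1}. For $f=E_\nu$, we say that a function has \emph{exponent} $z$ if it is multiplied by $|y|^z$ under left translation by $n(x)[y]$. Let $\eta_\nu$ be the smooth function of exponent $\frac12+\nu$ with
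\[
\eta_\nu(1)=0,\qquad\eta_\nu(wn(x))=\zeta(1+2\nu)\int_\R|u|^{\nu-1/2}W(u)e(ux)\,du.
\]
For $\Re\nu>\frac12$ put $\varphi(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(1)}\eta_\nu(\gamma g)$. At $g=n(x)[y]$, the term belonging to a cusp $\xi=\gamma^{-1}\infty\in\Q$ of denominator $c$ is
\begin{equation}\label{cuspterm}
\frac{\zeta(1+2\nu)}{c^{1+2\nu}}\int_\R|u|^{\nu-1/2}W(uy)e(u(x-\xi))\,du.
\end{equation}
So \eqref{four} follows from Poisson summation and the expansion $\lambda(m)m^{-\nu}=\zeta(1+2\nu)\sum_cr_c(m)c^{-1-2\nu}$ in Ramanujan sums. The function $\varphi$ continues holomorphically to $|\Re\nu|<\frac12$.

A continuous function invariant under a congruence subgroup is determined on $\mathrm{PSL}_2(\R)$ by its values at the points $n(x)[y]$ with $y>0$, because the orbit of $\infty$ is dense in $\mathbb P^1(\R)$. In particular $\varphi$ is even in $\nu$, and so its constant term is $\eta_\nu+\eta_{-\nu}$ for $\nu\neq0$.

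For any $f$, let $W^\vee$ be the Kirillov function of $g\mapsto\varphi(gw)$, and write $\widetilde W_\kappa(z)=\int_{\R^\times}W(y)\operatorname{sgn}(y)^\kappa|y|^{z-1}dy$. The local functional equation \cite{JL} is
\begin{equation}\label{lfe}
\widetilde{W^\vee_\kappa}(-z)=\gamma_\kappa(\tfrac12+z,f)\widetilde W_\kappa(z).
\end{equation}
For $\chi$ primitive modulo $q$, the twist $\varphi_\chi(g)=\tau(\overline\chi)^{-1}\sum_{x\bmod q}\overline\chi(x)\varphi(n(x/q)g)$ has the expansion \eqref{four} with an extra factor $\chi(m)$, and satisfies
\begin{equation}\label{twist}
\varphi_\chi(w[q^2]g)=\tau(\chi)^2q^{-1}\varphi_{\overline\chi}(g).
\end{equation}

\subsection{The spectral decomposition}
A smooth vector $\Psi\in L^2(X_N)$ of mean zero has an expansion
\begin{equation}\label{spec}
\Psi=\int_{(N)}\Psi_\pi\,d\pi,\qquad\|\Psi\|^2=\int_{(N)}\|\Psi_\pi\|^2d\pi,\qquad\Psi_\pi=\sum_{j\mid N/c_\pi}\psi_{\pi,j}|j.
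\end{equation}
Here $\psi_{\pi,j}\in\pi$ has level $c_\pi$, and its non-constant Fourier terms are as in \eqref{four}, with $\lambda_\pi$ and a Kirillov function $W_{\pi,j}$. Let $\Psi^\flat$ be the part of \eqref{spec} with $c_\pi>1$. For these $\pi$, cuspidal or not, $L(s,\pi)$ is entire.

Let $\|\cdot\|_k$ be the $L^2$-Sobolev norm of order $k$. The Casimir operator shows that $(1+|t_\pi|)^2\|\psi\|_k\ll\|\psi\|_{k+2}$ on $\pi$. We need two standard facts about vectors $\psi,\psi'\in\pi$ of level $c_\pi$; see \cite[Section 2]{BH2} for both.

\begin{itemize}
\item[(S1)] For $j,j'\mid N/c_\pi$ we have $\langle\psi|j,\psi'|j'\rangle=G_{jj'}\langle\psi,\psi'\rangle$, where the matrix $(G_{jj'})$ and its inverse have norm $O(N^\eps)$. Explicit orthonormal bases are given in \cite{BM,Yo}.
\item[(S2)] For some fixed $k$, the Kirillov function of $\psi$ satisfies
\[
W(y)\ll N^\eps\|\psi\|_k\min\big(|y|^{1/2-\theta_\pi-\eps},|y|^{-1}\big).
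\]
This combines the local bound \cite[Proposition 3.2.3]{MV} with the lower bounds for $L(1,\mathrm{Ad}^2\pi)$ from \cite{HL} and for Dirichlet $L$-functions on the $1$-line.
\end{itemize}

\subsection{Regularization}\label{reg}
Let $\varphi_1,\varphi_2$ be as in \eqref{four}, and let $\Phi$ be a finite sum of products $\varphi_1(\gamma_1g)\varphi_2(\gamma_2g)$ with $\gamma_j\in\mathrm{GL}_2(\Q)$. If one of the forms is cuspidal, put $\cE(\Phi)=0$. Otherwise, at each cusp the product of the constant terms consists of four terms, of exponents $1+\mu_1+\mu_2$ with $\mu_j=\pm\nu_j$. Summing one of these over all cusps in $\mathbb P^1(\Q)$ gives an Eisenstein series $\cE_{\mu_1,\mu_2}(\Phi)$, convergent for large $\Re\mu_j$ and continued meromorphically. Following \cite{Zag} and \cite[Section 4.3]{MV}, let $\cE(\Phi)$ be the sum of these four series, and put
\[
\Phi^0=\Phi-\cE(\Phi),\qquad\Phi^\natural=\Phi^0-(\text{mean value of }\Phi^0).
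\]
For generic parameters $\Phi^0$ has only the exponents $-\mu_1-\mu_2$, so it is a smooth vector in $L^2$. The maps $\Phi\mapsto\Phi^0,\Phi^\natural$ are linear and commute with rational left translations and with right translations.

For coprime $a,b$ let
\[
\Phi_{a,b}=(\varphi_1|a)(\varphi_2|b),\qquad\Phi_N=\Phi_{N,1}.
\]
We write $\Phi_{a,b,\pi}$ and $\Phi_{a,b}^\flat$ for the components of $\Phi_{a,b}^\natural$. An Atkin--Lehner involution of $X_{ab}$ carries $\Phi_{ab}$ to $\Phi_{a,b}$, so
\begin{equation}\label{AL}
\|\Phi_{a,b,\pi}\|_k=\|\Phi_{ab,\pi}\|_k.
\end{equation}

The vector $\Phi_{a,b}^\natural$ is holomorphic in $\nu_1,\nu_2$, also at non-generic points. Indeed, take a large prime $p\nmid ab$, and let $R$ be the product of the operators $\sT_p-p^{z-1/2}-p^{1/2-z}$ over $z=1$ and $z=1\pm\nu_1\pm\nu_2$. Then $R\Phi^\natural_{a,b}=R\Phi_{a,b}$ has no poles. On functions of mean zero $\|\sT_p\|\le2p^\theta$, so $R$ has a holomorphic inverse there.

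We also use Zagier's regularized integral $\int^{\mathrm{reg}}$ from \cite{Zag}. It applies to functions that at each cusp are, up to rapid decay, finite sums of terms of exponents $z\ne1$. It is the constant term, as $Y\to\infty$, of the integral truncated at height $Y$. Rescaling $Y$ at any cusp does not change it. Hence it is unchanged by passing to a subgroup of finite index and by rational left translation, and the usual adjointness relations hold for it.

\subsection{The part of conductor one}
For $d\mid N$, let $\Tr_d$ be the adjoint of the map $\Psi\mapsto\Psi|d$ from functions on $X_1$ to functions on $X_N$.

\begin{lemma}\label{old}
For generic parameters the following hold.

\textup{a)} $\Tr_d\Phi_N=\sum_{l\mid N}x_{d,l}\,\sA_l\Phi_1$, with $x_{d,l}\ll N^{-1/2+\eps}\rho(N)$.

\textup{b)} $\cE_{\mu_1,\mu_2}(\Phi_N)=\sum_{d\mid N}y_d\,\cE_{\mu_1,\mu_2}(\Phi_1)|d$, with $y_d\ll N^{-1/2+\eps}$.

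\textup{c)} $\|\Phi_N^0-\Phi_N^\flat\|\ll N^{-1/2+\eps}\rho(N)$.
\end{lemma}

\begin{proof}
a) The operations at different primes commute, so let $N=p^{i+j}$ and $d=p^j$. Consider the $p$-Hecke tree of a point $o\in X_1$. Then $\Tr_d\Phi_N(o)$ is the average of $\varphi_1(o_1)\varphi_2(o_2)$ over vertices $o_1,o_2$ at distances $i,j$ from $o$, in different directions.

Let $m_{1,i}(o')$ be the average of $\varphi_1$ over the vertices at distance $i\geq1$ in the direction of a neighbour $o'$ of $o$. The eigenvalue equation gives $p\,m_{1,i+1}+m_{1,i-1}=p^{1/2}\lambda_1(p)m_{1,i}$, with $m_{1,0}=\varphi_1(o)$. Hence
\begin{equation}\label{tree}
m_{1,i}(o')=p^{-i/2}\big(p^{1/2}\lambda_1(p^{i-1})\varphi_1(o')-\lambda_1(p^{i-2})\varphi_1(o)\big),
\end{equation}
where $\lambda_1(p^{-1})=0$. The average $\mathbb E\,m_{1,i}$ over $o'$ is $\varphi_1(o)$ times a factor $O(p^{i(\eps-1/2)}\rho(p^i))$. The same holds for $\varphi_2$, which settles the case $ij=0$. For $i,j\ge1$,
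\[
\Tr_d\Phi_N(o)=\frac{p+1}p\,\mathbb E\,m_{1,i}\cdot\mathbb E\,m_{2,j}-\frac1p\,\mathbb E(m_{1,i}m_{2,j}).
\]
By \eqref{tree}, this is a combination of $\Phi_1(o)$ and $\sA_p\Phi_1(o)$ with coefficients of the stated size.

b) At a cusp of denominator $c$, passing from a function $\Psi$ of level one to $\Psi|d$ multiplies a constant term of exponent $z$ by $((c,d)^2/d)^z$. So we must solve
\[
\sum_{d\mid N}y_d\Big(\frac{(c,d)^2}d\Big)^{1+\mu_1+\mu_2}=\Big(\frac{c^2}N\Big)^{1/2+\mu_1}\qquad(c\mid N).
\]
This system is multiplicative. For $N=p^n$ it reads
\[
\sum_{j=0}^ny_{p^j}\,p^{-(1+\mu_1+\mu_2)|j-k|}=p^{-n/2-(n-k)\mu_1-k\mu_2}\qquad(0\le k\le n).
\]
The matrix on the left has a tridiagonal inverse with bounded entries.

c) By a), $\Tr_d\Phi_N^0=\sum_lx_{d,l}\sA_l\Phi_1^0$, and this has norm $O(N^{-1/2+\eps}\rho(N))$. That bounds the mean value of $\Phi_N^0$. If $c_\pi=1$, the $\pi$-component of $\Tr_d\Phi_N^0$ is $\sum_jG_{jd}\psi_{\pi,j}$, so (S1) bounds the rest.
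\end{proof}

\subsection{Products of four forms}
Let $\varphi_1,\dots,\varphi_4$ be as in \eqref{four}, each attached to a cuspidal $f_j$ or to an Eisenstein series with its own parameter. For $(N,\ell)=1$ put
\[
I_{12,34}(N,\ell)=\int_{X_N}\sA_\ell\big((\varphi_1|N)\varphi_2\big)^\flat\cdot\big((\varphi_3|N)\varphi_4\big)^\flat.
\]

\begin{lemma}\label{fourpt}
We have
\[
I_{12,34}(N,\ell)=I_{13,24}(\ell,N)+O\Big((N\ell)^\eps\Big(\frac{\rho(N)^2}N+\frac{\rho(\ell)^2}\ell\Big)\Big).
\]
\end{lemma}

\begin{proof}
Both integrals are holomorphic in the parameters, so we take these to be generic. Let $\Phi=(\varphi_1|N)\varphi_2$ and $\Phi'=(\varphi_3|N)\varphi_4$. Then
\begin{multline*}
\int^{\mathrm{reg}}(\varphi_1|N\ell)(\varphi_2|\ell)(\varphi_3|N)\varphi_4\\
=\int\sA_\ell\Phi^0\cdot\Phi'^0+\int^{\mathrm{reg}}\sA_\ell\cE(\Phi)\cdot\Phi'+\int^{\mathrm{reg}}\Phi^0\cdot\sA_\ell\cE(\Phi').
\end{multline*}
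By Lemma \ref{old}c), the first term on the right is $I_{12,34}(N,\ell)+O(N^{-1+\eps}\rho(N)^2)$.

In the second term we insert Lemma \ref{old}b). Each level one series $E$ that appears has an exponent with real part near $1$, so $\sA_lE$ is $E$ times $O(l^\eps)$ for every $l$. By Lemma \ref{old}a),
\[
\int^{\mathrm{reg}}(E|d)\,\Phi'=\sum_{l\mid N}x'_{d,l}\int^{\mathrm{reg}}\sA_lE\cdot\varphi_3\varphi_4\ll N^{-1/2+\eps}\rho(N).
\]
So the second term is $O((N\ell)^\eps\rho(N)/N)$. The third is bounded in the same way, with $(\varphi_1\varphi_2)^0$ in place of $\varphi_3\varphi_4$. Finally, the left-hand side is unchanged if we exchange $N$ with $\ell$ and $\varphi_2$ with $\varphi_3$.
\end{proof}

Take $\ell=1$, $\varphi_3=\overline{\varphi_1}$ and $\varphi_4=\overline{\varphi_2}$. Since $I_{13,24}(1,N)=0$, we get $\|\Phi_N^\flat\|\ll N^\eps$. Lemma \ref{old}c) and the Leibniz rule now give, for all parameters and every $k$,
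\begin{equation}\label{L2}
\|\Phi_N^\natural\|_k\ll N^\eps.
\end{equation}

\section{Proof of Theorem \ref{thm1}}

\subsection{The set-up}
Fix $V\in C_c^\infty(0,\infty)$ such that $\widetilde V(\sigma)=\int V(y)y^{\sigma-1}dy$ is bounded away from zero in our parameter region. Put $\cW(u,v)=K(u/v)V(\sqrt{uv})$ for $u,v>0$. For a function $H$ on $\mathbb N^2$ and $y>0$, let
\begin{align*}
\cT[H]&=\sum_{u,v\geq1}\frac{H(u,v)}{(uv)^s}K\Big(\frac uv\Big),\\
\Phi[H](n(x)[y])&=\sum_{u,v\geq1}\frac{H(u,v)}{(uv)^{1/2}}\cW(uy,vy)e((u-v)x).
\end{align*}
For large $\Re s$ we have
\begin{equation}\label{mellin}
\int_0^\infty\Phi[H]([y])\,y^\sigma\frac{dy}y=\widetilde V(\sigma)\cT[H].
\end{equation}
We take $H$ in the span of the functions
\begin{align*}
H^*_{a,b,q}(u,v)&=\lambda_1(u/a)\lambda_2(v/b)\sums_{\chi\bmod q}\chi(u)\overline\chi(v),\\
H_{a,b,q}(u,v)&=\lambda_1(u/a)\lambda_2(v/b)\,q\,\delta_{u\equiv v\ (q)}
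\end{align*}
and their dilates $H(u/l,v/l)$. For large $\Re s$ we have $\cT_{a,b,q}=(ab)^s\cT[H^*_{a,b,q}]$.

By a dyadic partition and Fourier series, $\cW$ is a rapidly convergent sum of products $W_1(u)W_2(v)$ with $W_j\in\mathcal S$. Identities may be checked on such products. We then attach $\varphi_1$ to $(f_1,W_1(y))$ and $\varphi_2$ to $(f_2,W_2(-y))$, and find
\begin{align}
\Phi[H_{a,b,q}](g)&=(ab)^{-1/2}\sum_{x\bmod q}\Phi_{a,b}(n(x/q)g),\label{PhiH}\\
\Phi[H^*_{a,b,q}]&=(ab)^{-1/2}\sums_{\chi\bmod q}\chi(-a)\overline\chi(b)\,(\varphi_{1,\chi}|a)(\varphi_{2,\overline\chi}|b).\label{PhiHs}
\end{align}
So $\Phi=\Phi[H]$ extends uniquely to an automorphic function on $\mathrm{PSL}_2(\R)$, to which Section \ref{reg} applies.

Let $\mathrm c_\infty$ and $\mathrm c_0$ denote the constant terms at the cusps $\infty$ and $0$. In the spectral expansion of $\Phi^\natural$ only unitary Eisenstein series have constant terms. Thus $\mathrm c_\infty\Phi^\natural([y])\ll_\Phi y^{1/2}$ and $\mathrm c_0\Phi^\natural([y])\ll_\Phi y^{-1/2}$ for all $y>0$. Therefore
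\[
\cM[H]=\frac1{\widetilde V(\sigma)}\int_0^\infty(\Phi^\natural-\mathrm c_\infty\Phi^\natural-\mathrm c_0\Phi^\natural)([y])\,y^\sigma\frac{dy}y
\]
converges for $|\Re\sigma|<\frac12$. It is linear in $H$, and dilation by $l$ multiplies it by $l^{-2s}$. We shall prove that
\begin{equation}\label{two}
(ab)^s\cM[H^*_{a,b,q}]=\cT_{a,b,q}-\cP_{a,b,q},\qquad(ab)^s\cM[H_{a,b,q}]=\cM_{a,b,q}.
\end{equation}

\subsection{Primitive characters}\label{prim}
We first deduce \eqref{rec1}--\eqref{cbound} from \eqref{two}. Both $H_{a,b,q}$ and $H^*_{a,b,q}$ are products of functions on $\Z_p^2$, each invariant under multiplying $(u,v)$ by a unit. The factors agree for $p\nmid q$. For $p^n\parallel q$ they are
\[
D_n=\lambda_1(p^{v_p(u)})\lambda_2(p^{v_p(v)})\,p^n\delta_{u\equiv v\ (p^n)},\qquad P_n=\sums_{\chi\bmod p^n}\chi(u)\overline\chi(v).
\]
Let $U_n$ be the restriction of $D_n$ to pairs of units, and let $\sX,\sY$ be the substitutions $u\mapsto u/p$ and $v\mapsto v/p$. Put
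\begin{align*}
R_0&=(1-\lambda_1(p)\sX+\sX^2)(1-\lambda_2(p)\sY+\sY^2),\\
R_n&=(\lambda_1(p^n)-\lambda_1(p^{n-1})\sX)(\lambda_2(p^n)-\lambda_2(p^{n-1})\sY)\qquad(n\geq1).
\end{align*}
If $u\equiv v\pmod{p^n}$, then either $u$ and $v$ have the same valuation $j<n$, or $p^n$ divides both. The Hecke relations and the orthogonality of characters therefore give, for $n\geq1$,
\begin{equation}\label{local}
\begin{split}
D_n&=\sum_{j<n}\lambda_1(p^j)\lambda_2(p^j)(p\sX\sY)^jU_{n-j}+(p\sX\sY)^nR_nD_0,\\
(1-1/p)U_n&=R_0D_0+P_1+\dots+P_n.
\end{split}
\end{equation}
This expresses $D_n$ through $D_0,P_1,\dots,P_n$.

Conversely, let $\sum_j\varrho_jx^j$ be the reciprocal of $\sum_j\lambda_1(p^j)\lambda_2(p^j)x^j$. It is the inverse Rankin--Selberg Euler factor divided by $1-x^2$, so $\varrho_j\ll p^{2\theta j}$. Then
\[
U_n=\sum_{j<n}\varrho_j\big((p\sX\sY)^jD_{n-j}-(p\sX\sY)^nR_{n-j}D_0\big).
\]
Together with the second line of \eqref{local}, this expresses $P_n$ through $D_0,\dots,D_n$.

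Multiply these relations over $p\mid q$ and apply $(ab)^s\cM[\,\cdot\,]$. Each factor $\sX\sY$ is a dilation and becomes the scalar $p^{-2s}$. An unpaired $\sX^i$ occurs only in front of $D_0$, and only with $i\le2$. It gives the factor $p^{-is}$ and replaces $a$ by $ap^i$. The same holds for $\sY^i$ and $b$. This defines $c_q$ and $c_q'$, and proves \eqref{rec1} and \eqref{rec2}. In both directions, the local coefficient of a term with modulus $p^k$ and $i$ unpaired factors is $O(p^{\eps n+2\theta(n-k)-i/2})$. This is \eqref{cbound}.

\subsection{Computation of the main term}\label{polar}
Let $H=H^*_{a,b,q}$, $\Phi=\Phi[H]$ and $\cE=\cE(\Phi)$, with generic parameters. For large $\Re s$ we insert
\begin{equation}\label{three}
\Phi=\mathrm c_\infty\Phi+(\cE-\mathrm c_\infty\cE)+(\Phi^\natural-\mathrm c_\infty\Phi^\natural)
\end{equation}
into \eqref{mellin}, multiply by $(ab)^s/\widetilde V(\sigma)$, and continue each part in $s$.

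\subsubsection*{The first part} This is the diagonal $u=v$. It contributes $\phi^*(q)K(1)Z_{a,b}(s;f_1,f_2)$, which accounts for the first term of \eqref{recipe}.

\subsubsection*{The second part} Consider $\cE_{\mu_1,\mu_2}$, at first for large $\Re\mu_j$. Each of the two factors in \eqref{PhiHs} is a sum of terms like \eqref{cuspterm}. The coefficient of the term at $\xi$ is the Fourier coefficient at $\xi\in\Q/\Z$ of the limit-periodic function $\chi(u)\lambda_1(u/a)u^{-\mu_1}$, respectively $\overline\chi(v)\lambda_2(v/b)v^{-\mu_2}$. We multiply the terms at the same $\xi$ and sum over $\xi$. By Parseval's identity, the $k$-th Fourier coefficient of $\cE_{\mu_1,\mu_2}(n(x)[y])$ is
\[
\mathfrak S(k)\int u^{\mu_1-1/2}(u-k)^{\mu_2-1/2}\,\cW(uy,(u-k)y)\,du,
\]
where $\mathfrak S(k)$ is the mean value of $H(u,u-k)u^{-\mu_1}(u-k)^{-\mu_2}$ over the integers $u>\max(0,k)$.

Now $\lambda_1(u/a)u^{-\mu_1}=a^{-\mu_1}\sum_{al\mid u}l^{-2\mu_1}$. For primitive $\chi$, the mean of $\chi(u)\overline\chi(u-k)$ is $r_q(k)/q$. Hence
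\[
\mathfrak S(k)=\frac{\phi^*(q)r_q(k)}{q\,a^{\mu_1}b^{\mu_2}}\sum_{\substack{(l_1l_2,q)=1\\(al_1,bl_2)\mid k}}\frac{(al_1,bl_2)}{ab\,l_1^{1+2\mu_1}l_2^{1+2\mu_2}}.
\]
With $z=\sigma-\mu_1-\mu_2$, the contribution of $\cE_{\mu_1,\mu_2}$ is $J\cdot(ab)^s\sum_{k\geq1}\mathfrak S(k)k^{-z}$, where
\[
J=\int_{u(u-1)>0}|u|^{\mu_1-s}|u-1|^{\mu_2-s}K\Big(\frac u{u-1}\Big)du.
\]

Since $\sum_{k\geq1}r_q(k)k^{-z}=q^{1-z}\gamma_0(z)\zeta^{(q)}(1-z)$, where a superscript removes Euler factors, we get
\[
(ab)^s\sum_{k\ge1}\frac{\mathfrak S(k)}{k^z}=\frac{\phi^*(q)\gamma_0(z)}{q^z}\cdot\frac{\zeta^{(q)}(1-z)}{a^{1-s+\mu_1}b^{1-s+\mu_2}}\sum_{(l_1l_2,q)=1}\frac{(al_1,bl_2)^{1-z}}{l_1^{1+2\mu_1}l_2^{1+2\mu_2}}.
\]
The expression after the dot is the continuation of
\[
\sum_{\substack{al_1m_2=bl_2m_1\\(l_1l_2m_1m_2,q)=1}}l_1^{-s-\mu_1}\,l_2^{-s-\mu_2}\,m_1^{s-1-\mu_1}\,m_2^{s-1-\mu_2},
\]
as one sees by summing over $m_1,m_2$ first. This is the last $Z_{a,b}$ in \eqref{recipe}.

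The integral $J$ is holomorphic for $\Re z>0$. Put $z_1=s-\mu_1+it$ and $z_2=s-\mu_2-it$. The Fourier transform of $\operatorname{sgn}(u)^\kappa|u|^{-z_j}$ is $\gamma_\kappa(z_j)\operatorname{sgn}(\xi)^\kappa|\xi|^{z_j-1}$. So for $\Re z_j<1$ and $\Re z>0$,
\[
\int_\R\frac{\operatorname{sgn}(u(u-1))^\kappa}{|u|^{z_1}|u-1|^{z_2}}\,du=(-1)^\kappa\frac{\gamma_\kappa(z_1)\gamma_\kappa(z_2)}{\gamma_0(z)}.
\]
Averaging over $\kappa$ gives $\gamma_0(z)J=\frac12\sum_\kappa(-1)^\kappa\int\gamma_\kappa(z_1)\gamma_\kappa(z_2)F(t)\,dt$, and the right side is holomorphic for $\Re z_j<1$. This accounts for the double sum in \eqref{recipe}.

\subsubsection*{The third part} Split the $y$-integral at $1$, and add and subtract $\mathrm c_0\Phi^\natural$. The Mellin transform of the last part of \eqref{three} then continues to $|\Re\sigma|<\frac12$ as
\begin{equation}\label{split}
\widetilde V(\sigma)\cM[H]+\int_0^1\mathrm c_0\Phi^\natural([y])y^\sigma\frac{dy}y+\int_1^\infty\mathrm c_0\Phi^\natural([y])y^\sigma\frac{dy}y.
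\end{equation}
The first integral is to be continued from the right, and the second converges for $\Re\sigma<\frac12$.

The function $\mathrm c_0\Phi([y])$ is the mean over $x$ of $\Phi(wn(x)[1/y]w)$. We apply \eqref{twist} to both factors in \eqref{PhiHs}. The Gauss sums cancel, the frequencies are $m/(aq^2)$ and $n/(bq^2)$, and the mean picks out $m=aj$, $n=bj$. Thus $\mathrm c_0\Phi^\natural([y])$ is a finite combination of powers of $y$, plus
\[
\Delta(y)=\frac{\phi^*(q)}{ab}\sum_{\substack{j\ne0\\(j,q)=1}}\frac{\lambda_1(a|j|)\lambda_2(b|j|)}{|j|}\,(W_1^\vee W_2^\vee)\Big(\frac j{q^2y}\Big),
\]
which decays rapidly as $y\to0$. A power of $y$ makes opposite contributions to the two integrals in \eqref{split}. So their sum is the continuation of $\int_0^\infty\Delta(y)y^{\sigma-1}dy$ from very negative $\Re\sigma$. After multiplication by $(ab)^s$, this is
\[
\phi^*(q)q^{-2\sigma}Z_{b,a}(1-s;f_1,f_2)\int_{\R^\times}W_1^\vee(y)W_2^\vee(y)|y|^{-\sigma-1}dy.
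\]
By Parseval's identity and \eqref{lfe}, the last integral equals
\[
\frac12\sum_\kappa\int_\R\gamma_\kappa(s+it,f_1)\gamma_\kappa(s-it,f_2)\widetilde W_{1,\kappa}(\tfrac\sigma2+it)\widetilde W_{2,\kappa}(\tfrac\sigma2-it)\frac{dt}{2\pi}.
\]
For $\cW$ itself, the product of the two Mellin transforms becomes $2\pi\widetilde V(\sigma)F(t)$. This accounts for the second term of \eqref{recipe}.

Finally, we continue $\cT_{a,b,q}$ itself from large $\Re s$. For $q>1$ it is entire. For $q=1$, in the variable $z=s+it$, the poles at $1\pm\nu_1$ and $\sigma\pm\nu_2$ cross the line of integration, and the continuation is $\cT_{a,b,1}-\mathcal R_{a,b}$. This proves the first identity in \eqref{two}. It also shows that $\cP_{a,b,q}$ is holomorphic at non-generic parameters, since the other two terms are.

\subsection{The spectral side}
We expand $\Phi_{a,b}^\natural$, formed with $\cW$, by \eqref{spec}, and insert the result in \eqref{PhiH}. The Sobolev norms of the components decay rapidly in $t_\pi$, so $\cM[H_{a,b,q}]$ may be computed term by term.

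The constant terms of a single component are combinations of powers of $y$. By the splitting \eqref{split}, its contribution is therefore the continuation of the Mellin transform of its non-constant Fourier terms. The sum over $x$ in \eqref{PhiH} keeps the frequencies divisible by $q$. Since $(q,ab)=1$, the term $\psi_{\pi,j}|j$ gives the Dirichlet series
\[
q\,j^{-\sigma}\sum_{h\geq1}\frac{\lambda_\pi(qh)}{(qh)^{1/2+\sigma}}=j^{-\sigma}q^{1/2-\sigma}\Lambda_\pi(q)L(\tfrac12+\sigma,\pi).
\]
This proves the second identity in \eqref{two}, with
\begin{equation}\label{defTheta}
\Theta_{a,b}(\pi)=\frac{(ab)^{\sigma/2}}{\widetilde V(\sigma)}\sum_{j\mid ab/c_\pi}j^{-\sigma}\int_{\R^\times}W_{\pi,j}(y)|y|^{\sigma-1}dy.
\end{equation}

\subsection{Estimates}
By the computation behind \eqref{RS}, for generic parameters each $Z$ in \eqref{recipe} is $O((abq)^\eps\rho(ab)(ab)^{-1/2})$. The gamma factors are $O((1+|t|)^\eps)$, and $\mathcal R_{a,b}\ll(a/b+b/a)^{1/2+\eps}$. This proves \eqref{Pbound}.

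To control the dependence of $\Theta_{a,b}$ on $T$, we write
\begin{equation}\label{sep}
\cW(u,v)=T\sum_iW_{1,i}(u)W_{2,i}(v)\,\omega_i(u-v),\qquad\sum_iS(W_{1,i})S(W_{2,i})\ll_S1
\end{equation}
for every continuous seminorm $S$ on $\mathcal S$. Here each $\omega_i$ is either the constant $1/T$, or a Schwartz function with $|\omega_i(y)|\le(1+T|y|)^{-1}$.

To see this, take a smooth $V_0$ supported in $[\frac12,2]$ and equal to $1$ near $1$, and take $V_1\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac12,2]$. By \eqref{K}, all seminorms of $(1-V_0(u/v))\cW(u,v)$ are bounded, and this part gives the terms with $\omega_i=1/T$. The other part is $T\,\mathcal U(u,v,T(u-v))$, where
\[
\mathcal U(u,v,x)=T^{-1}(V_0K)\Big(1+\frac x{Tv}\Big)V_1\Big(\frac uv\Big)V(\sqrt{uv}).
\]
This has fixed compact support in $(u,v)$, and all its derivatives are $O((1+|x|)^{-C})$. A Fourier series in $(u,v)$ completes the proof of \eqref{sep}.

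Let $\Phi^{(i)}$ be formed with $W_{1,i},W_{2,i}$. The factor $\omega_i(u-v)$ is produced by averaging right translates by $n(\xi)$ against $\widehat{\omega_i}(\xi)$. So it multiplies each $W_{\pi,j}(y)$ by $\omega_i(y)$. From (S1), (S2) and \eqref{AL} we obtain
\begin{equation}\label{ThetaPhi}
\Theta_{a,b}(\pi)\ll(abT)^\eps\,T^{1/2+\theta_\pi}\sum_i\|\Phi^{(i)}_{ab,\pi}\|_k.
\end{equation}
Minkowski's inequality and \eqref{L2} now give \eqref{Theta2}.

It remains to prove \eqref{Theta1}. Write $\nu=\nu_1$ and $N=ab$. As in the proof of Lemma \ref{old}b), for large $\Re\nu$ we have
\[
(\varphi_1|N)(g)=N^{-1/2-\nu}\sum_{l\mid N}l^{1+2\nu}\prod_{p\mid l}(1-p^{-1-2\nu})\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(l)}\eta_\nu(\gamma g).
\]
Let $\psi\in\pi$ be a cusp form of level $N$. In the $l$-th term of $\langle\Phi_N,\psi\rangle$ we replace $\psi$ by its projection $\sum_j\psi_j|j$ to level $l$, and unfold. This gives a factor $\iota(l)^{-1}$. For each $j\mid l/c_\pi$ it also gives the series
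\[
j^{-\nu}\zeta(1+2\nu)\sum_n\lambda_2(jn)\lambda_\pi(n)n^{-1/2-\nu},
\]
times the integral over $n(\R)\backslash G$ of $\eta_\nu/\zeta(1+2\nu)$ against the Whittaker functions of $\varphi_2$ and $\overline{\psi_j}$. For small $\Re\nu$ that integral converges absolutely, and is $O(N^\eps\|\psi\|_k)$ by (S1) and (S2). So \eqref{RS} gives
\[
\langle\Phi_N,\psi\rangle\ll N^{-1/2+\eps}\rho(N/c_\pi)\,|L(\tfrac12+\nu,f_2\times\pi)|\,\|\psi\|_k.
\]
The same holds for all derivatives of $\Phi_N$. For $k'\geq k$ we have $\|\Phi_{N,\pi}\|_{k'}^2=\langle\mathcal D\Phi_N,\Phi_{N,\pi}\rangle$ with a fixed differential operator $\mathcal D$. Hence
\[
\|\Phi_{N,\pi}\|_{k'}\ll N^{-1/2+\eps}\rho(N/c_\pi)|L(\tfrac12+\nu,f_2\times\pi)|.
\]
With \eqref{ThetaPhi} and $k'$ large, this proves \eqref{Theta1}. \qed

\section{Proof of Theorem \ref{thm2}}

\subsection{Initial reductions}
By \eqref{ThetaPhi}, Minkowski's inequality, the Leibniz rule and a dyadic decomposition, it suffices to prove that
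\begin{equation}\label{goal}
\sum_N\Omega\Big(\frac NQ\Big)\frac{\iota(N)}N\int_{(N)}|L(\tfrac12+\sigma,\pi)|^2\|\Phi_{N,\pi}\|^2\,d\pi\ll Q^{1+\eps}
\end{equation}
for $\varphi_1,\varphi_2$ as in \eqref{four} and a fixed non-negative $\Omega\in C_c^\infty(0,\infty)$. The convexity bound and \eqref{L2} dispose of the $\pi$ with $c_\pi=1$, and of those with $|t_\pi|>Q^\eps$.

For the other $\pi$ we use the approximate functional equation \cite[Theorem 5.3]{IK}. Write its summation variable as $n_1h$, with $n_1\mid N^\infty$ and $(h,N)=1$. We truncate at $h\le H=Q^{1/2+2\eps}$ and separate variables by Mellin inversion. The sum over $n_1$ is $O(N^\eps)$. Hence
\[
|L(\tfrac12+\sigma,\pi)|^2\ll1+Q^\eps\int_\R\Big|\sum_{h\le H,\ (h,N)=1}\frac{\lambda_\pi(h)}{h^{1/2+\eps+i\tau}}\Big|^2e^{-|\tau|}\,d\tau.
\]
The term $1$ is acceptable by \eqref{L2}. In the other term we drop the restriction on $t_\pi$ by positivity. We are left with
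\[
\Sigma=\sum_N\Omega\Big(\frac NQ\Big)\frac{\iota(N)}N\Big\|\sum_{h\le H,\ (h,N)=1}x_h\sT_h\Phi_N^\flat\Big\|^2,
\]
where $|x_h|\le h^{-1/2}$ and $x_h$ does not depend on $N$.

\subsection{Exchanging the level and the Hecke operator}
By the Hecke relations and \eqref{hecke}, $\sT_h\sT_{h'}$ is a combination of the $\sA_\ell$ with $\ell j^2=hh'$. The coefficients are $O(Q^\eps\ell^{1/2})$ and do not depend on $N$. With $\varphi_3=\overline{\varphi_1}$ and $\varphi_4=\overline{\varphi_2}$, we get
\[
\Sigma\ll Q^\eps\sum_{\ell j^2\le H^2}\frac1j\Big|\sum_{(N,\ell j)=1}\Omega\Big(\frac NQ\Big)\frac{\iota(N)}NI_{12,34}(N,\ell)\Big|.
\]
We apply Lemma \ref{fourpt}. By \eqref{rho}, its error term contributes
\[
\ll Q^\eps\sum_{\ell\le H^2}\sum_{N\asymp Q}\Big(\frac{\rho(N)^2}N+\frac{\rho(\ell)^2}\ell\Big)\ll Q^{1+\eps}.
\]

In $I_{13,24}(\ell,N)$ the variable $N$ appears only through the operator $\sA_N$ on $X_\ell$. By \eqref{hecke}, the $N$-sum acts on a component $\pi$ of level $\ell$ as the scalar
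\[
\frac1{2\pi i}\int_{(2)}\widetilde\Omega(z)Q^z\,\frac{L^{(\ell j)}(\frac12+z,\pi)}{\zeta^{(\ell j)}(2+2z)}\,dz.
\]
Only $\pi$ with $c_\pi>1$ occur, so we can move to $\Re z=-\frac12+\eps$ without meeting a pole. There the convexity bound gives $L(\frac12+z,\pi)\ll c_\pi^{1/2}(1+|z|+|t_\pi|)$. The omitted Euler factors cost at most
\[
\prod_{p\mid\ell j}(2+|\lambda_\pi(p)|)\ll Q^\eps(\ell j/c_\pi)^{1/2},
\]
because $|\lambda_\pi(p)|\le1$ for $p\mid c_\pi$. So the scalar is
\[
\ll Q^\eps(\ell j/Q)^{1/2}(1+|t_\pi|)\ll Q^\eps(1+|t_\pi|).
\]
By the Cauchy--Schwarz inequality and \eqref{L2} in level $\ell$, the $N$-sum of the terms $I_{13,24}(\ell,N)$ is $O(Q^\eps)$. Summing over $\ell$ and $j$ gives $\Sigma\ll Q^{1+\eps}$, which proves \eqref{goal}. \qed

\section{Applications}

We begin with a standard density estimate, in a form that treats $q$ and $T$ together.

\begin{lemma}\label{dens}
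For $(q,N)=1$ and $T\geq1$,
\[
\int_{(N)}\frac{|\Lambda_\pi(q)|^2T^{2\theta_\pi}}{(1+|t_\pi|)^5}\,d\pi\ll(NqT)^\eps\big(N+(qT)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Holomorphic forms and Eisenstein series have $\theta_\pi=0$ and $\Lambda_\pi(q)\ll q^\eps$, so it is enough to count them. For Maa{\ss} forms of conductor $N_0\mid N$, we apply the Kuznetsov formula \cite[Chapter 16]{IK} of level $N_0$, with both indices equal to some $m\mid q$, and with
\[
h(t)=(3+T^{2it}+T^{-2it})(1+t^2)^{-2}.
\]
Then $h(t_\pi)\gg T^{2\theta_\pi}(1+|t_\pi|)^{-4}$, and a newform has harmonic weight $\gg N_0^{-1-\eps}(1+|t_\pi|)^{-\eps}$. The diagonal term is $O(1)$.

In the Bessel transform we move to $\Re(2it)=\frac12+\eps$, where $J_{2it}(x)/\cosh(\pi t)\ll x^{1/2+\eps}$ for all $x>0$. The transform is thus $O((xT)^{1/2+\eps})$. By Weil's bound, the Kloosterman term is
\[
\ll\sum_{N_0\mid c}\frac{(m,c)^{1/2}}{c^{1/2-\eps/2}}\Big(\frac{mT}c\Big)^{1/2+\eps}\ll\frac{(mT)^{1/2+2\eps}}{N_0}.\qedhere
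\]
\end{proof}

We apply the Cauchy--Schwarz inequality in \eqref{defM}. Lemma \ref{dens} and Theorem \ref{thm2} give
\begin{equation}\label{meansq}
\sum_{\substack{ab\le Q\\(a,b)=(ab,q)=1}}|\cM_{a,b,q}|^2\ll(qTQ)^\eps\,qT\,Q\big(Q+(qT)^{1/2}\big).
\end{equation}

From now on $\lessapprox$ hides a factor $(qTM)^\eps$. We may assume that $\alpha,\beta$ have norm $1$ and are supported on integers coprime to $q$. For an array indexed by coprime $a,b$, write
\[
\langle\mathcal X_{a,b}\rangle=\sum_h\sum_{(a,b)=1}\alpha_{ah}\overline{\beta_{bh}}\,\mathcal X_{a,b}\lessapprox\Big(\sum_{a,b\le M}|\mathcal X_{a,b}|^2\Big)^{1/2}.
\]
The inequality follows from Cauchy--Schwarz and the divisor bound. The moment in Theorem \ref{thm3} is $\langle\cT_{a,b,q}\rangle$. Let $d,r_1,r_2$ be as in Theorem \ref{thm1}, and put $r=r_1r_2$. Then \eqref{meansq} with $Q=M^2r$, and \eqref{Pbound} with \eqref{rho}, give
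\begin{align}
\langle\cM_{ar_1,br_2,d}\rangle&\lessapprox(dT)^{1/2}M^2r+(dT)^{3/4}Mr^{1/2},\label{M1}\\
\langle\cP_{ar_1,br_2,d}\rangle&\lessapprox dT+Mr^{1/2}.\label{P1}
\end{align}
We write $\mathcal B(d)=dT+(dT)^{1/2}M^2$, and note that $(dT)^{3/4}M\le\mathcal B(d)$.

\subsection{Proof of Theorem \ref{thm4}}
Take $s$ real, $\lambda_2=\overline{\lambda_1}$, $\beta=\alpha$ and $F(t)=e^{-t^2/T^2}$. By \eqref{rec2}, \eqref{cbound}, \eqref{M1} and \eqref{P1},
\[
\sum_{d,r_1,r_2}c_q'(d,r_1,r_2)\langle\cT_{ar_1,br_2,d}\rangle\lessapprox\mathcal B(q).
\]
The left side equals
\[
\sum_{d\mid q}\ \sums_{\chi\bmod d}\int_\R|L(s+it,f_1\times\chi)A(t,\chi)|^2\prod_{p^n\parallel q}\varpi_p(\chi,t)\,F(t)\,dt,
\]
where the local weights can be read off from \eqref{local}. If $p^k\parallel d$ with $k\geq1$, then
\[
\varpi_p=\frac p{p-1}\sum_{j\le n-k}|\lambda_1(p^j)|^2p^{-j\sigma}\geq1.
\]
If $p\nmid d$, then
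\[
\varpi_p=\frac p{p-1}R_0\sum_{j<n}|\lambda_1(p^j)|^2p^{-j\sigma}+p^{-n\sigma}R_n,
\]
evaluated at $\sX=\overline\sY=\chi(p)p^{-s-it}$. This is non-negative, since $R_0$ and $R_n$ are then squared absolute values. Keeping only $d=q$, we obtain
\begin{equation}\label{upper}
\sums_{\chi\bmod q}\int_{-T}^T|L(s+it,f_1\times\chi)A(t,\chi)|^2dt\lessapprox\mathcal B(q)
\end{equation}
for all $q$ and $T$. Translating $t$ and twisting $\alpha$ extends this to complex $s$.

Now take $s=\frac12$ and sum \eqref{upper} over the divisors of $q$. The missing Euler factors of imprimitive characters cost $q^\eps$, so we get the first bound of Theorem \ref{thm4}. For the second, we bound the subharmonic function $|L(\frac12+z,f\times\chi)\sum_m\alpha_m\chi(m)m^{-z}|^2$ at $z=0$ by its mean over a disc whose radius is small in terms of $\eps$. We then apply \eqref{upper} with $T=1$ on each vertical segment. \qed

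\subsection{Proof of Theorem \ref{thm3}}
By \eqref{rec1}, the error term is
\begin{equation}\label{err}
\sum_{d,r_1,r_2}c_q(d,r_1,r_2)\langle\cM_{ar_1,br_2,d}\rangle.
\end{equation}
The bound \eqref{M1} is too weak for large $r$, so we derive a second one. Expand $\cM_{ar_1,br_2,d}$ by \eqref{rec2}. This produces moments to moduli $d'\mid d$, in which the extra twists are factors of modulus one. By the Cauchy--Schwarz inequality, the decay of $F$ and \eqref{upper}, each of these moments is $\lessapprox\mathcal B(d')$. The polar terms are bounded by \eqref{P1}. Using \eqref{cbound} and $2\theta\le\frac12$, we find
\[
\langle\cM_{ar_1,br_2,d}\rangle\lessapprox\mathcal B(d)+d^{1/2}Mr^{1/2}.
\]
We combine this with \eqref{M1}, and bound the minimum by the geometric mean:
\begin{align*}
\langle\cM_{ar_1,br_2,d}\rangle&\lessapprox(dT)^{3/4}Mr^{1/2}+\min\big(\mathcal B(d),(dT)^{1/2}M^2r\big)\\
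&\ll r^{1/2}\big((dT)^{3/4}M+(dT)^{1/2}M^2\big).
\end{align*}
In \eqref{err} the factor $r^{1/2}$ is cancelled by \eqref{cbound}. The remaining factor $(q/d)^{2\theta}$ is absorbed when we replace $d$ by $q$. There are $O(q^\eps)$ terms, so \eqref{err} is $\lessapprox(qT)^{3/4}M+(qT)^{1/2}M^2$. \qed

\end{document}
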